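# The complex Monge–Ampère equation with pluripolar right-hand side

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a projective manifold of dimension $n\ge2$ with a real ample class, we solve $(\omega+dd^c\varphi)^n=\mu$ for every measure $\mu$ of the right mass on a complete pluripolar Cantor set. The solutions have zero Lelong numbers and are dense among all $\omega$-plurisubharmonic functions. In particular, Green functions with one isolated pole always exist, and counterexamples to the zero mass conjecture are dense. Locally, every finite measure on an analytic set of codimension at least two is a Monge–Ampère measure. This fails in codimension one, which gives a negative answer to a question of Phong.

## 1. Introduction

Throughout, $n\ge 2$, $dd^c=\frac i\pi\partial\bar\partial$, $\mathrm{MA}(u)=(dd^cu)^n$ and $\omega_\psi=\omega+dd^c\psi$.

### Known results

The zero mass conjecture of Guedj and Rashkovskii predicted that an isolated plurisubharmonic (psh) singularity with zero Lelong number carries no Monge–Ampère mass. He, Li and Xu [HLX] proved it in $\mathbb C^2$ under a directional Lipschitz condition. Deng, Li, Liu, Wang and Zhou [DLL] proved it under a weaker growth condition. Li and Xia [LX] then disproved it by an explicit polynomial iteration.

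Qin [Q] adapted that iteration to construct one-pole Green functions with prescribed Lelong number on projective spaces and their products, extending examples of Coman and Guedj [CG]. In general this Lelong number is at most the Seshadri constant. Qin showed that the bound need not be attained, and raised the question whether all smaller values occur.

Behind the conjecture lies a larger problem: *which measures on pluripolar sets are Monge–Ampère measures?* Measures vanishing on pluripolar sets are understood [Ce], and a subsolution yields a solution [ACCH]. Under extra conditions there are non-existence results on subvarieties [ACH]. The problem is called "fully open" in [DGZ, §2.2], and [ACLR] notes that only one atomless example was known.

### New results

Call a compact set **admissible** if it is totally disconnected and locally complete pluripolar. Finite sets are admissible, and so are products of compact polar subsets of $\mathbb C$. A psh function that is locally bounded off an admissible set locally has compact singularities. Its Monge–Ampère measure is therefore well defined and continuous along decreasing sequences [Bł].

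**Theorem A.** *Let $X$ be a projective $n$-fold and $\omega$ a Kähler form with class in $NS(X)_{\mathbb R}$. Let $\mu$ be a positive measure on an admissible set $K$, with $\mu(X)=\int_X\omega^n$. Then*
$$(\omega+dd^c\varphi)^n=\mu$$
*has an $\omega$-psh solution that is locally bounded on $X\setminus K$ and has zero Lelong number at every point. Such solutions are $L^1$-dense in $\mathrm{PSH}(X,\omega)$.*

**Corollary.** *Let $p\in X$ and $0\le\lambda<\varepsilon(\omega,p)$, the Seshadri constant. There is an $\omega$-psh function $\varphi$, locally bounded off $p$, with $\omega_\varphi^n=(\int_X\omega^n)\delta_p$ and Lelong number $\lambda$ at $p$.*

Below, $\mathcal F(\Omega)$ is Cegrell's class of functions with zero boundary values and finite mass (see §6).

**Theorem B.** *Let $\Omega\subset\mathbb C^n$ be a bounded hyperconvex domain, and $\mu=\mu_0+\mu_1$ a sum of finite positive measures on $\Omega$. Suppose that $\mu_0$ vanishes on pluripolar sets, and that $\mu_1$ is carried by a countable union of admissible sets and analytic sets of codimension at least two. Then $\mu=\mathrm{MA}(u)$ for some $u\in\mathcal F(\Omega)$.*

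For example, area measure on a complex line in the ball of $\mathbb C^3$ is a Monge–Ampère measure. The codimension bound is sharp.

**Theorem C.**

*(a) Let $u$ be psh with well-defined Monge–Ampère measure, and let $H$ be a smooth hypersurface. Then $\mathbf 1_H\mathrm{MA}(u)$ is carried by a set that is pluripolar in $H$.*

*(b) Let $H$ be a smooth hypersurface in a compact Kähler $n$-fold $(X,\omega)$. A measure on $H$ that vanishes on the pluripolar subsets of $H$ is not the Monge–Ampère measure of any $\varphi\in DMA(X,\omega)$.*

Here $\varphi\in DMA(X,\omega)$ means that $\omega_{\varphi_j}^n$ has the same limit for all sequences of bounded $\omega$-psh functions $\varphi_j\downarrow\varphi$. Phong [DGZ, Question 12] asked whether area measure on a smooth anticanonical curve in the blow-up of $\mathbb P^2$ is such a limit. By (b), it is not.

We do not treat transcendental classes in Theorem A, and we do not characterize the whole range of the operator.

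### Method

Given a Kähler form $\omega_\psi$, solve the linear equation $(\omega+dd^cG)\wedge\omega_\psi^{n-1}=\mu$. Then
$$\omega_\psi^n-\mu=dd^c\big((\psi-G)\,\omega_\psi^{n-1}\big).\tag{1}$$
We lower $\psi$ almost to $G$ on a thin tube around a curve of high degree. The new form $\omega_\psi^{n-1}$ concentrates on the tube, so the right side of (1) becomes small. The main work is to show that $G$ barely changes, which allows iteration.

This is a convex integration scheme; compare [LP] for the real equation. We also borrow the ideas of quantitative transversality [Do], of controlling a Laplacian by an auxiliary Monge–Ampère equation [GPS], of subextension [CZ] and of envelopes [GLZ].

**Notation.** A *Kähler potential* is a smooth $\psi$ with $\omega_\psi>0$. For a Kähler form $\alpha$, "$\alpha$-subharmonic" refers to $\Delta_\alpha=\mathrm{tr}_\alpha dd^c$. Psh functions are $\alpha$-subharmonic for every $\alpha$.

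$M_\epsilon$ denotes a regularized maximum. It is smooth, convex, nondecreasing, and commutes with adding constants. It satisfies $\max\le M_\epsilon\le\max+\epsilon$, and $M_\epsilon(x,y)=\max(x,y)$ when $|x-y|\ge\epsilon$. For standard pluripotential theory we refer to [GZ].

## 2. Harmonic convergence

Let $\alpha_m$ be Kähler forms on $X$. We say that $\alpha_m\to\omega$ **harmonically** on an open set $D$ if the following holds along every subsequence. Whenever $v_m$ are uniformly bounded continuous $\alpha_m$-subharmonic functions on an open subset of $D$, the upper limit
$$\bar v(x)=\limsup_{m\to\infty,\ y\to x}v_m(y)$$
is $\omega$-subharmonic. This is a local property.

**Lemma 1.** *Suppose that for every $x\in D$ and every smooth $f$ with $\Delta_\omega f(x)>0$, there are continuous $\alpha_m$-subharmonic functions $f_m\to f$ uniformly near $x$. Then $\alpha_m\to\omega$ harmonically on $D$.*

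*Proof.* If $\bar v$ is not subharmonic, then $\bar v+f$ has a strict local maximum at $x$ for some such $x$ and $f$. This contradicts the maximum principle for $v_m+f_m$ on a small ball about $x$. ∎

**Lemma 2.** *Let $\psi_m$ be Kähler potentials that tend to $0$ uniformly and are bounded in $C^\gamma(X)$ for some $\gamma>0$. Then $\alpha_m=\omega_{\psi_m}\to\omega$ harmonically.*

*Proof.* If $\Psi$ is Hölder continuous and $\omega$-psh, then $\omega_\Psi^n(E)\le A\,\mathrm{Cap}(E)^2$ for some $A$ and all Borel sets $E$, where $\mathrm{Cap}$ is the Monge–Ampère capacity [DNS, DDG].

The best constants $A_m$ for the measures $\alpha_m^n$ are bounded. Otherwise choose $A_{m_k}\ge k2^{kn}$ and put $\Psi=\sum_{k\ge1}2^{-k}\psi_{m_k}$. This function is Hölder continuous and $\omega_\Psi^n\ge2^{-kn}\alpha_{m_k}^n$, a contradiction.

Let $x,f$ be as in Lemma 1, with $f$ extended to $X$. For small $s>0$, the function $\chi=sf$ is a Kähler potential, and $g=\omega_\chi^n/\omega^n$ satisfies $g(x)>1$. By Yau's theorem, solve
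$$\omega_{\varphi_m}^n=c_m\,g\,\alpha_m^n,\qquad \sup_X v_m=0,\quad\text{where } v_m=\varphi_m-\chi .$$
We have $\alpha_m^n-\omega^n=dd^c\psi_m\wedge R_m$ with $R_m=\sum_j\alpha_m^j\wedge\omega^{n-1-j}$. Hence $c_m\to1$.

By Kołodziej's estimate, the $v_m$ are uniformly bounded. By the Chern–Levine–Nirenberg and Cauchy–Schwarz inequalities, $dd^c(gv_m)\wedge R_m$ has bounded total variation. Therefore
$$\int dv_m\wedge d^cv_m\wedge\omega_\chi^{n-1}\le\int(-v_m)(\omega_{\varphi_m}^n-\omega_\chi^n)=-\int\psi_m\,dd^c(gv_m)\wedge R_m+o(1)\to0 .$$
Poincaré's inequality and Hartogs' lemma give $v_m\to0$ in $L^1$. The display then gives $\int(-v_m)\,\omega_{\varphi_m}^n\to0$.

Put $a_m(y)=\omega_{\varphi_m}^n(\{v_m<-y\})$. For $0<t\le1$, the comparison principle gives
$$t^n\,\mathrm{Cap}\{v_m<-y-t\}\le Ca_m(y),\qquad\text{hence}\qquad a_m(y+t)\le C't^{-2n}a_m(y)^2 .$$
For fixed $\epsilon\in(0,1)$ we have $a_m(\epsilon)\to0$. Iterating with $t=2^{-k}\epsilon$ gives $a_m(2\epsilon)=0$ for large $m$, and so $v_m\ge-3\epsilon$.

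Thus $f_m=(\varphi_m-\psi_m)/s\to f$ uniformly. By the arithmetic–geometric mean inequality, $s\Delta_{\alpha_m}f_m\ge n(c_mg)^{1/n}-n>0$ near $x$. Apply Lemma 1. ∎

## 3. Thin tubes around curves

In §§3–4, $\omega$ is any Kähler form with class in $NS(X)_{\mathbb R}$.

### 3.1. The curves

Write $[\omega]$ as a real combination of the Chern classes of $k$ line bundles, and put $\delta=1/(3k)$. By Dirichlet's approximation theorem, for infinitely many $m$ there is a Hermitian holomorphic line bundle $L_m$ with curvature $m\theta_m$, where
$$\theta_m=\omega+O(m^{-1-3\delta})\quad\text{in }C^\infty .$$
From now on $m\to\infty$ along this sequence.

**Lemma 3.** *There is $a>0$ such that, for large $m$, some $F_m\in H^0(X,L_m)^{n-1}$ satisfies $|F_m|\le1$ and*
$$|F_m(x)|+|\xi\cdot\nabla F_m(x)|\ge m^{-a}\quad\text{for all }x\in X\text{ and all unit }\xi\in\mathbb C^{n-1}.$$

*Proof.* Cauchy's estimates on balls of radius $m^{-1/2}$ give $\|s\|_{C^2}\le m^C\|s\|_{L^2}$ for sections $s$, and $\dim H^0(X,L_m)\le m^C$. By Hörmander's theorem, every $1$-jet of norm one is attained by a section of $L^2$ norm at most $m^C$.

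Take the components of $F$ to be independent standard Gaussian sections. Let $J(x,[\xi])=|F(x)|+|\xi\cdot\nabla F(x)|$ on $X\times\mathbb P^{n-2}$. For a suitable $C_1$, with probability at least $1/2$ we have $|F|\le m^{C_1}$ and $J$ is $m^{C_1}$-Lipschitz.

For fixed $(x,\xi)$, the Gaussian vector $(F(x),\xi\cdot\nabla F(x))\in\mathbb C^{2n-1}$ has density at most $m^{C_2}$. So $J(x,[\xi])\le2m^{C_1}\epsilon$ with probability at most $m^{C_3}\epsilon^{4n-2}$.

There is an $\epsilon$-net in $X\times\mathbb P^{n-2}$ with $O(\epsilon^{-(4n-4)})$ points. Take $\epsilon=m^{-C_3}$. With positive probability, $|F|\le m^{C_1}$ and $J\ge\epsilon$ everywhere. Divide $F$ by $m^{C_1}$. ∎

Put $Z_m=\{F_m=0\}$, a smooth curve, and $\tau_m=\frac1m\log|F_m|\le0$. The function $\tau_m$ is $\theta_m$-psh. Off $Z_m$, the form $\theta_m+dd^c\tau_m$ is pulled back from $\mathbb P^{n-2}$, so it has **rank at most $n-2$**.

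By Lemma 3 and Cauchy's estimate, $\sup_B\tau_m\to0$ on every ball $B$. By compactness and Hartogs' lemma, $\tau_m\to0$ in $L^1$.

Lemma 3 and the quantitative inverse function theorem give $b>0$ with the following properties. Put $r=m^{-b}$. On compact subsets of any fixed chart, for large $m$:

* for each $x\in Z_m$ there is a holomorphic map $p_x:B(x,2r)\to Z_m\cap B(x,4r)$ that is the identity on $Z_m\cap B(x,2r)$;
* if $|F_m(y)|\le r^2$, then $\mathrm{dist}(y,Z_m)\le|F_m(y)|/r$.

Define
$$\eta=(4b+2)\frac{\log m}m,\qquad N_m=\{\tau_m<-\eta\}.$$
Every point of the tube $N_m$ lies within $r^3m^{-2}$ of $Z_m$.

### 3.2. A barrier

Choose a smooth nonincreasing function $q$ on $\mathbb R$ with
$$q=m^{-\delta}\ \text{ on }(-\infty,-2\eta-\eta^2],\qquad q=m^{-1-2\delta}\ \text{ on }[-2\eta,\infty).$$
Define $\Phi$ by $\Phi(0)=0$ and $\Phi'=1-q$. If $u$ is smooth and $\theta_m$-psh, then, with $q$ and $q'$ evaluated at $u$,
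$$\omega_{\Phi(u)}=\big[\omega-(1-q)\theta_m\big]+(1-q)(\theta_m+dd^cu)-q'\,du\wedge d^cu.\tag{2}$$
The bracket lies between $(1-o(1))q\omega$ and $(1+o(1))q\omega$. So $\Phi(u)$ is a Kähler potential.

Put $\beta=1/(1+\delta)$ and $\kappa=(1-\beta)/2$. Let $\Xi$ vanish near $-\infty$ and satisfy
$$\Xi'=\frac{(m^\delta q)^{-\beta}-1}{m-1}.$$
Then $\Xi'$ increases from $0$ to $1$ across $[-2\eta-\eta^2,-2\eta]$. The smooth function $b_m=\Xi(\tau_m)$ satisfies
$$0\le b_m\le3\eta,\qquad b_m\le\eta^2\ \text{ on }\{\tau_m\le-2\eta\},\qquad b_m\ge\eta/2\ \text{ on }\{\tau_m\ge-3\eta/2\}.\tag{3}$$

**Lemma 4.** *Let $\alpha=\omega_{\Phi(u)}$, and let $D$ be an open set such that $u=\tau_m$ on $D\cap\{\tau_m>-3\eta\}$. For large $m$, on $D$,*
$$\Delta_\alpha b_m\le\Big(\frac1m-\kappa\,\mathbf 1_{\{\tau_m\ge-2\eta\}}\Big)\,\mathrm{tr}_\alpha\omega .$$

*Proof.* It suffices to work where $\tau=\tau_m>-3\eta$. Put $\Lambda=\mathrm{tr}_\alpha\omega$. The last two terms of (2) together have rank at most $n-1$. Evaluating on a null vector gives $\Lambda\ge(1-o(1))/q\to\infty$.

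Formula (2) also gives
$$\mathrm{tr}_\alpha(\theta_m+dd^c\tau)\le2n,\qquad -q'\,\mathrm{tr}_\alpha(d\tau\wedge d^c\tau)\le1 .$$
In particular $\Delta_\alpha\tau\le-(1-o(1))\Lambda$. Since $\Xi''=\beta\big(\Xi'+\frac1{m-1}\big)(-q'/q)$, we obtain
$$\Delta_\alpha b_m\le(1+o(1))\,\beta\Big(\Xi'+\frac1{m-1}\Big)\Lambda-(1-o(1))\,\Xi'\Lambda\le\Big(\frac1m-\kappa\,\Xi'\Big)\Lambda.\qquad∎$$

Now fix a smooth function $\zeta:X\to[-4,1]$ and consider the Kähler potentials
$$\psi_m^\zeta=\Phi\big(M_\eta(\tau_m,\eta\zeta)\big).$$
They are $O(\eta)$. Their Lipschitz constants are at most $m^C$, because $\tau_m$ enters only where $\tau_m\ge-5\eta$. By interpolation they are bounded in $C^\gamma$ for small $\gamma$. Lemma 2 gives
$$\omega+dd^c\psi_m^\zeta\to\omega\quad\text{harmonically on }X.\tag{4}$$

### 3.3. Positive trace becomes positivity on the tube

**Lemma 5.** *Let $D\subset X$ be open. Let $\vartheta$ be a smooth closed real $(1,1)$-form near $\overline D$ with $\vartheta\wedge\omega^{n-1}>0$. There are $c>0$ and smooth functions $k_m$ on $N_m\cap D$ with*
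$$\sup|k_m|\to0,\qquad\vartheta+dd^ck_m\ge c\,\omega .$$

*Proof.* **Step 1.** Let $B=\{|z|<R\}$ be a coordinate ball, and let $h\in C^\infty(\overline B)$ be $\omega$-harmonic. For $B'\Subset B$, we construct continuous psh functions $v_m$ on $N_m\cap B'$ with $v_m-h\to0$ uniformly.

Let $h_m$ be the harmonic function on the Riemann surface $Z_m\cap B$ with boundary values $h$. For large $A$, both functions $\pm h+A(|z|^2-R^2)$ are psh. These barriers show that $h_m$ exists and that
$$|h_m-h|\le A(R^2-|z|^2).\tag{5}$$
For $y\in N_m\cap B'$ put
$$v_m(y)=\sup\Big\{h_m(p_x(y))+\frac{|y|^2-|y-x|^2}m\ :\ x\in Z_m,\ |y-x|<r\Big\}.$$
Each competitor is pluriharmonic in $y$.

Let $y'\in Z_m$ be a point nearest to $y$. The function $h_m\circ p_x$ is pluriharmonic and uniformly bounded on $B(x,2r)$. By the gradient estimate,
$$|h_m(p_x(y))-h_m(y')|\le Cr^{-1}|y-y'|\le Cr^2m^{-2}.$$
This is much smaller than $r^2/m$, so only points $x$ with $|y-x|<r/2$ affect the supremum. Hence $v_m$ is continuous and psh, and $v_m(y)=h_m(y')+O(1/m)$.

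It remains to show that $h_m-h\to0$ uniformly on $Z_m\cap B'$. Let $\alpha_m$ be the forms in (4) for $\zeta\equiv-4$. Lemma 4 applies to them on all of $X$. Take $A_1=\sup|h|+AR^2+1$, and put
$$\tilde v_m=\max\big(v_m-4A_1b_m/\eta,\ -A_1\big)+\epsilon_m|z|^2 .$$
By (3), the maximum extends by $-A_1$ outside $N_m$. Since $m\eta\to\infty$, Lemma 4 shows that $\tilde v_m$ is $\alpha_m$-subharmonic for suitable $\epsilon_m\to0$.

As $B'$ is arbitrary, the upper limit of $\tilde v_m$ is defined on $B$. It is $\omega$-subharmonic by (4), and at most $h+A(R^2-|z|^2)$ by (5). By the maximum principle it is at most $h$. Since $b_m=0$ on $Z_m$, we get $h_m\le h+o(1)$ on $Z_m\cap B'$. The same argument for $-h$ completes Step 1.

**Step 2.** Choose $c>0$ so that $\vartheta'=\vartheta-2c\omega$ has positive trace on $\overline D$. In coordinates centred at $x\in\overline D$, write $\vartheta'=dd^cf$. Choose $c_x>0$ with $\Delta_\omega(f-c_x|z|^2)(x)=0$.

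Let $h$ be $\omega$-harmonic on $\{|z|<2R\}$ with boundary values $f-c_x|z|^2$. The maximum principle gives $h=f-c_x|z|^2+O(R^3)$. Let $v_m$ approximate $h$ as in Step 1. For small $R$ and large $m$, the function
$$v_m-f+c_xR^2/2\qquad\text{on }N_m\cap\{|z|\le R\}$$
is $\vartheta'$-psh and $O(R^2)$. It is positive for $|z|\le R/2$ and negative near $|z|=R$.

Cover $\overline D$ by finitely many of the balls $\{|z|<R/2\}$, and take the maximum of the corresponding functions. This is a continuous $\vartheta'$-psh function on $N_m\cap D$. It is as small as we wish if the radii are small and $m$ is large. A diagonal choice and Richberg's smoothing theorem give $k_m$. ∎

## 4. Lowering the potential along a tube

Let $\mu$ be a positive measure with $\mu(X)=\int\omega^n$. A **$\mu$-potential** for a Kähler form $\alpha\in[\omega]$ is an upper semicontinuous solution $G$ of
$$(\omega+dd^cG)\wedge\alpha^{n-1}=\mu,$$
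chosen to be locally $\alpha$-subharmonic up to a smooth function. It exists, is unique up to a constant, and is smooth off $\operatorname{supp}\mu$.

**Proposition 6.** *Let $\ell\le0$ be smooth and vanish near $\operatorname{supp}\mu$. Assume that $\omega_\ell\wedge\omega^{n-1}>0$ on $X$, and that $\omega_\ell>0$ on $\{\ell=0\}$. Then there are Kähler forms $\alpha_m=\omega_{\psi_m}$ such that:*

1. *$\ell-o(1)\le\psi_m\le o(1)$ uniformly, and $\psi_m\to0$ in $L^1$;*
2. *$\int_X|\psi_m-\ell|\,\omega\wedge\alpha_m^{n-1}\to0$;*
3. *if $G$ is a $\mu$-potential for $\omega$, there are $\mu$-potentials $G_m$ for $\alpha_m$ with $G_m-G\to0$ uniformly.*

*Proof.* **Construction.** Apply Lemma 5 with $D=X$ and $\vartheta=\omega_\ell$. Choose positive numbers $\epsilon_m\to0$ with $|k_m|\le\epsilon_m$. Let $\chi$ be a cutoff supported in $\{\omega_\ell>0\}$ and equal to $1$ on an open neighbourhood $E$ of $\{\ell=0\}$. The function
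$$k_m'=M_{\epsilon_m}\big(k_m+(2-4\chi)\epsilon_m,\ 0\big)$$
vanishes on $N_m\cap E$, and equals its first entry off $\operatorname{supp}\chi$. Extend it by $0$ to $E$. Then $\omega_\ell+dd^ck_m'\ge c'\omega$ on $N_m\cup E$, for some fixed $c'>0$.

Let $W$ be the interior of $\{\ell=0\}$. Choose a smooth $\zeta:X\to[-4,1]$ with $\zeta=1$ near $\operatorname{supp}\mu$ and $\operatorname{supp}(\zeta+4)\subset W$. For large $m$, the function $\ell_m=\ell+k_m'+\eta\zeta$ is $\theta_m$-psh on $N_m\cup E$. It satisfies $\ell_m\le-4\eta$ wherever $\zeta=-4$. Define
$$u_m=M_\eta(\tau_m,\ell_m)\ \text{ on }N_m\cup E,\qquad u_m=\tau_m\ \text{ elsewhere}.$$
The two formulas agree near the boundary of $N_m\cup E$, so $u_m$ is smooth and $\theta_m$-psh. Put $\psi_m=\Phi(u_m)$.

**Proof of 1.** We have $\max(\tau_m,\ell-o(1))\le u_m\le o(1)$, and $\psi_m-u_m\to0$ uniformly.

**Proof of 2.** By the rank bound, the measure $\omega\wedge(\theta_m+dd^cu_m)^{n-1}$ is carried by $\{\tau_m\le\ell_m+\eta\}$. On this set $|\psi_m-\ell|=o(1)$. The mass of the measure tends to $\int\omega^n$.

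By (2), $\alpha_m\ge(1-m^{-\delta})(\theta_m+dd^cu_m)$. So the same set carries all but $o(1)$ of the mass of $\omega\wedge\alpha_m^{n-1}$. Since $\psi_m-\ell$ is uniformly bounded, 2 follows.

**Harmonic convergence.** We claim that $\alpha_m\to\omega$ harmonically on $X$. On $W$ we have $\psi_m=\psi_m^\zeta$, so (4) applies.

On $X\setminus\operatorname{supp}(\zeta+4)$, Lemma 4 applies, and we verify the criterion of Lemma 1. Suppose $\Delta_\omega f>0$ and $dd^cf\ge-A\omega$ on a small closed ball. By Lemma 5 there are psh functions $\hat f_m$ on its intersection with $N_m$, with $|\hat f_m-f|\le\epsilon'_m\to0$. Put
$$f_m=\max\big(\hat f_m-b_m/\eta,\ f-\epsilon'_m-2\eta\big)-\frac A\kappa b_m+\epsilon_m''|z|^2 .$$
By (3), the second entry is the larger one where $\tau_m\ge-3\eta/2$. So $f_m$ extends outside $N_m$. Also by (3), the first entry is strictly larger where $\tau_m\le-2\eta$.

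By Lemma 4, for suitable $\epsilon_m''\to0$, the first branch of $f_m$ is $\alpha_m$-subharmonic on $N_m$, and the second is $\alpha_m$-subharmonic on $\{\tau_m>-2\eta\}$. Hence $f_m$ is $\alpha_m$-subharmonic. It tends to $f$ uniformly, which proves the claim.

**Proof of 3.** On a fixed neighbourhood $W_0$ of $\operatorname{supp}\mu$, the function $\psi_m$ is constant and $\alpha_m=\omega$. So $d_m=G_m-G$ is smooth on $X$ and $\omega$-harmonic on $W_0$. Normalize $\max d_m=0$.

Suppose that $s_m=-\min d_m$ stays away from $0$ along a subsequence. Put $e_m=d_m/s_m$. Passing to a further subsequence, we may assume that $1/s_m$ converges and that $e_m$ converges locally uniformly on $W_0$.

Near a point outside $\operatorname{supp}\mu$, write $\omega=dd^c\rho$. There $G+\rho$ is $\omega$-harmonic and $e_m+(G+\rho)/s_m$ is $\alpha_m$-harmonic. By harmonic convergence, the upper limits of $e_m$ and of $-e_m$ are $\omega$-subharmonic on $X$, hence constant. These constants are $0$ and $1$. This contradicts the convergence on $W_0$. ∎

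## 5. Proof of Theorem A

Replace $K$ by $\operatorname{supp}\mu$, which is a closed subset of an admissible set $K_0$. Since $K$ is totally disconnected, it can be covered by finitely many disjoint, arbitrarily small open sets whose boundaries miss $K$. Also, the algebra $\mathcal T$ of smooth functions that are locally constant near $K$ is dense in $C^0(X)$.

**Lemma 7.** *For every open $U\supset K$ and every $t>0$, there is a Kähler potential $w$ supported in $U$, with $-t\le w\le0$ and $w=-t$ near $K$.*

*Proof.* Locally, $K_0$ is the $-\infty$ locus of a negative psh function that is smooth off $K_0$ [De, Ch. III, Lemma 2.2]. Cover $K$ by small disjoint open sets $O_i\subset U$ whose boundaries miss $K_0$, with such a function $v_i$ on each. Take cutoffs $\chi_i\in C_c^\infty(O_i)$ equal to $1$ near $K_0\cap O_i$. For small $s>0$, put $w=M_{t/2}(s\sum\chi_iv_i,-t)$. ∎

**Lemma 8.** *Let $G$ be a $\mu$-potential for $\omega$, and let $f>G$ be continuous. Let $Q\subset X\setminus K$ be compact and $\epsilon>0$. There is a neighbourhood $U$ of $K$ with the following property. For every Kähler potential $w$ supported in $U$, some $\mu$-potential $G_w$ for $\omega_w$ satisfies $G_w<f$ on $X$ and $|G_w-G|\le\epsilon$ on $Q$.*

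*Proof.* Let $w_k$ be any Kähler potentials whose supports shrink to $K$, and let $G_k$ be $\mu$-potentials for $\omega_{w_k}$. Cover $K$ by disjoint open sets $O_i$ as above, with $\omega=dd^c\rho_i$ near $\overline{O_i}$. Normalize $G_k$ to have the same maximum as $G$ on $X\setminus\bigcup O_i$.

By the maximum principle for $G_k+\rho_i$, the $G_k$ are uniformly bounded above. Off $K\cup\operatorname{supp}w_k$ they solve $\Delta_\omega G_k=-n$. Since $K$ is polar, $X\setminus K$ is connected. By Harnack's inequality, a subsequence converges locally uniformly on $X\setminus K$. The limit is bounded above, so it extends across $K$ to a $\mu_\infty$-potential $G_\infty$ for $\omega$, with $\mu_\infty$ supported on $K$.

For $\chi\in\mathcal T$ and large $k$, Stokes' theorem gives
$$\int\chi\,d\mu=\int\chi\,\omega^n+\int G_k\,dd^c\chi\wedge\omega^{n-1}.$$
The right side tends to $\int\chi\,d\mu_\infty$. So $\mu_\infty=\mu$ and $G_\infty=G$. Thus $G_k\to G$ locally uniformly off $K$.

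Finally, take the $O_i$ so small that $f$ and $\rho_i$ oscillate on them by much less than $\inf(f-G)>0$. The maximum principle then gives $G_k<f$ for large $k$. ∎

A **state** is a pair $(\psi,G)$, where $\psi$ is a Kähler potential, $G$ is a $\mu$-potential for $\omega_\psi$, and $G<\psi$.

**Proposition 9.** *Given a state $(\psi,G)$, a compact set $Q\subset X\setminus K$ and $\epsilon>0$, there is a state $(\psi',G')$ with*
$$\psi'\le\psi+\epsilon,\qquad\|\psi'-\psi\|_{L^1}\le\epsilon,\qquad\sup_Q|G'-G|\le\epsilon,\qquad\int_Q(\psi'-G')\,\omega\wedge\omega_{\psi'}^{n-1}\le\epsilon .$$

*Proof.* It suffices to obtain these bounds with a fixed multiple of $\epsilon$. We may assume $\epsilon<1/10$ and $G<\psi-4\epsilon$. Fix $t>\sup_Q(\psi-G)+2$.

We may change the reference form to $\omega_\psi$, subtracting $\psi$ from all potentials. In the last integral we keep the original form as the first factor.

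**Step 1: make $G$ very negative on $K$.** Change the reference form so that $\psi=0$. Take $U$ from Lemma 8 with $f=-4\epsilon$. Shrink it so that $\omega=dd^c\rho$ on $U$ with $|\rho|\le\epsilon$. Lemma 7 gives $\tilde w$ supported in $U$, with $\tilde w=-6\epsilon$ on an open set $U'\supset K$. For $0<s<1$, put
$$\psi_1=M_\epsilon\big(\tilde w,\ -(1-s)\rho-3\epsilon\big)\ \text{ on }U,\qquad\psi_1=0\ \text{ elsewhere}.$$
This is a Kähler potential with $-4\epsilon\le\psi_1\le0$, and $\omega_{\psi_1}=s\omega$ on $U'$. Lemma 8 gives a state $(\psi_1,G_1)$ with $G_1<-4\epsilon$, and with $|G_1-G|\le\epsilon$ on $Q$.

On $U'$, the negative function $G_1+\rho$ satisfies $dd^c(G_1+\rho)\wedge\omega^{n-1}=s^{1-n}\mu$. By the Riesz decomposition, $G_1+\rho\le-s^{1-n}\Pi$, where $\Pi$ is the Green potential of $\mu$ in $U'$. The function $\Pi$ is independent of $s$, lower semicontinuous, and positive on $K=\operatorname{supp}\mu$. For small $s$ we therefore have
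$$G_1<\psi_1-2t-2\quad\text{on }K .$$

**Step 2: lower $\psi$ near $K$.** Change the reference form so that $\psi_1=0$. Choose a continuous $f$ with $G_1<f\le0$ and $f=-2t-2$ on an open set $O\supset K$.

Take $w$ from Lemma 7, of depth $t$, supported in a sufficiently small neighbourhood of $K$ inside $O$. Since $K$ has zero volume, we may assume $\|w\|_{L^1}\le\epsilon$. By Lemma 8, some $\mu$-potential $G_2$ for $\omega_w$ satisfies $G_2<f$, and $|G_2-G_1|\le\epsilon$ on $Q$. In particular $G_2>-t+1$ on $Q$.

**Step 3: lower $\psi$ along a tube.** Put $\sigma=\epsilon/t$ and
$$\ell=M_1\big((1-\sigma)G_2,\,-t\big).$$
This function has the following properties.

* On $O$ we have $\ell=-t\le w$, with equality near $K$. In particular $\ell$ is smooth, and $\omega_\ell>0$ on $O$.
* Off $O$ we have $\ell<0=w$.
* We have $\omega_\ell\wedge\omega_w^{n-1}>0$ everywhere, because both entries of $M_1$ have this property off $K$.
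* We have $\ell-G_2\ge-\sigma\max G_2>0$ on $X$, and $\ell-G_2\le\epsilon$ on $Q$.

Apply Proposition 6 to the Kähler form $\omega_w$ and the function $\ell-w$. Take $\psi'=w+\psi_m$, with a $\mu$-potential $G'=G_2+o(1)$. Since $\psi'\ge\ell-o(1)$, this is a state for large $m$. The first three bounds follow from parts 1 and 3 of Proposition 6. By part 2, the last integral is at most $\epsilon\int\omega^n+o(1)$. ∎

**Proof of Theorem A.** Any Kähler potential $\psi_0$ belongs to a state, since we may subtract a constant from $G_0$. Let $Q_j$ be a compact exhaustion of $X\setminus K$. Apply Proposition 9 repeatedly with $(Q_j,\epsilon_j)$, to obtain states $(\psi_j,G_j)$.

At stage $j\ge1$, choose $\epsilon_j\le\epsilon_{j-1}/2$ so small that every $\omega$-psh function within $L^1$-distance $2\epsilon_j$ of $\psi_j$ has all its Lelong numbers below $1/j$. This is possible because $\psi_j$ is smooth, $X$ is compact, and the Lelong number is jointly upper semicontinuous in the function and the point.

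The functions $\psi_j+2\epsilon_j$ decrease to an $\omega$-psh function $\varphi$ with $\|\varphi-\psi_j\|_{L^1}\le2\epsilon_j$. So $\varphi$ has zero Lelong numbers. For $i\ge j$ we have $\psi_i>G_i\ge G_j-2\epsilon_j$ on $Q_j$. So $\varphi$ is locally bounded off $K$, and $\omega_{\psi_j}^n\to\omega_\varphi^n$.

For $\chi\in\mathcal T$, the form $dd^c\chi$ is supported in $Q_j$ for large $j$. By (1),
$$\int\chi\,(\omega_{\psi_{j+1}}^n-\mu)=\int(\psi_{j+1}-G_{j+1})\,dd^c\chi\wedge\omega_{\psi_{j+1}}^{n-1}=O(\epsilon_j).$$
Hence $\omega_\varphi^n=\mu$. Density follows because $\epsilon_0$ is arbitrary and Kähler potentials are dense in $\mathrm{PSH}(X,\omega)$. ∎

**Proof of the Corollary.** The case $\lambda=0$ is Theorem A. For $\lambda>0$, let $\pi:Y\to X$ be the blow-up of $p$, with exceptional divisor $E$. The class $\pi^*[\omega]-\lambda[E]$ contains a Kähler form $\omega'$. Write $\pi^*\omega+dd^cg=\omega'+\lambda[E]$.

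Theorem A gives an $\omega'$-psh function $\varphi'$ whose mass is concentrated at one point of $E$ and which is locally bounded elsewhere. Then $g+\varphi'$ descends to an $\omega$-psh function $\varphi$. Off $p$, this function is locally bounded and has zero Monge–Ampère measure. So all its mass is at $p$. Its Lelong number at $p$ is the generic Lelong number of $g+\varphi'$ along $E$, which is $\lambda$. ∎

## 6. Proof of Theorem B

Write $\mathbf m(u)=\int_\Omega\mathrm{MA}(u)$. The class $\mathcal E_0(\Omega)$ consists of bounded psh functions with zero boundary values and finite mass. The class $\mathcal F(\Omega)$ consists of limits of decreasing sequences in $\mathcal E_0$ with bounded masses. We use the following known facts.

* **(F1)** [Ce, Bł] $\mathcal F$ is a convex cone on which $\mathrm{MA}$ is continuous along decreasing sequences. Each member is a decreasing limit of continuous functions in $\mathcal E_0$, and only $0$ has zero mass. A negative psh function with well-defined Monge–Ampère measure agrees near any given compact set with a member of $\mathcal F$.
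* **(F2)** [Ce] Integration by parts holds in $\mathcal F$, and $\int dd^cu_1\wedge\dots\wedge dd^cu_n\le\prod\mathbf m(u_i)^{1/n}$. If $u\in\mathcal F$ and $u\le v\le0$ with $v$ psh, then $v\in\mathcal F$. For psh $\phi\le0$, the integral $\int(-\phi)\,dd^cu_1\wedge\dots\wedge dd^cu_n$ decreases when the $u_i\in\mathcal F$ increase.
* **(F3)** [Ce] A finite measure vanishing on pluripolar sets equals $\mathrm{MA}(u)$ for some $u\in\mathcal F$. It is absolutely continuous with respect to $\mathrm{MA}(v)$ for some $v\in\mathcal E_0$.
* **(F4)** [ACCH] If $w\in\mathcal F$ and $\mu\le\mathrm{MA}(w)$, then $\mu=\mathrm{MA}(u)$ for some $u\in\mathcal F$ with $u\ge w$. If $w\le u$ in $\mathcal F$, then $\mathrm{MA}(w)\ge\mathrm{MA}(u)$ on pluripolar sets.
* **(F5)** [GZ] The Monge–Ampère measure of a psh envelope vanishes where the obstacle is locally continuous and is not touched. If $v\le w$ are bounded and psh, then $\mathrm{MA}(v)\le\mathrm{MA}(w)$ on $\{v=w\}$.

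**Lemma 10.** *Let $w_i\in\mathcal F$ with $\sum\mathbf m(w_i)<\infty$. Then some $w\in\mathcal F$ satisfies $w\le w_i$ for all $i$, and $\mathbf m(w)\le\sum\mathbf m(w_i)$.*

*Proof.* Take $w_{i,j}\in\mathcal E_0$ decreasing to $w_i$. By (F4), solve $\mathrm{MA}(v_j)=\sum_{i\le j}\mathrm{MA}(w_{i,j})$ with $v_j\ge\sum_{i\le j}w_{i,j}$. The comparison principle gives $v_j\le w_{i,j}$ for $i\le j$. By (F2), the functions $(\sup_{j\ge k}v_j)^*\in\mathcal E_0$ have mass at most $\sum\mathbf m(w_i)$. They decrease to the required $w$. ∎

Let $\mathcal M=\{\mathrm{MA}(u):u\in\mathcal F(\Omega)\}$.

**Step 1: every finite measure on an admissible set $K\subset\Omega$ lies in $\mathcal M$.** Apply Theorem A on $\mathbb P^n$, with a suitable multiple of the Fubini–Study form. This gives a psh function on $\mathbb C^n$, locally bounded off $K$, with the given Monge–Ampère measure. Now use (F1) and (F4).

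**Step 2: admissible graphs.** Let $n\ge3$, and let $S\subset\mathbb D^{n-2}$ be compact and totally disconnected. We construct a continuous $g:S\to\mathbb D$ such that
$$\Gamma=\{(0,g(x),x):x\in S\}$$
is admissible. We use maximum norms.

The function $g$ will be a uniform limit of locally constant functions $g_j$. At stage $j$, refine the previous partition of $S$ into clopen sets $S_{j,i}$ of diameter at most $e^{-2^j}$, and pick $x_{j,i}\in S_{j,i}$. Let $g_j$ be a small perturbation of $g_{j-1}$ that takes distinct values $y_{j,i}$ on these sets. On $\mathbb D^{n-1}$ put
$$w_j(y,x)=\sum_i\max\Big(\epsilon_j\log\frac{|y-y_{j,i}|}2,\ 2^{-j}\log\frac{\|x-x_{j,i}\|}2\Big).$$
Choose $\epsilon_j\le2^{-j}$ so small that, for each $y$, omitting a term with $y_{j,i}$ nearest to $y$ leaves a sum at least $-2^{-j}$. Make all later perturbations so small that $|g-g_j|\le e^{-1/\epsilon_j}$.

Then $w_j\le-1$ on the graph of $g$. At a point at distance $d>0$ from the graph, $w_j\ge2^{-j}(\log(d/4)-1)$ for large $j$. So $\sum_j\max(w_j,-1)$ is psh and equals $-\infty$ exactly on the graph. Its maximum with $\log|z_1|$ shows that $\Gamma$ is admissible.

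**Step 3: every nonzero finite measure $\lambda$ on an analytic set of codimension at least two dominates a nonzero member of $\mathcal M$.** For $n=2$ this follows from Step 1, so let $n\ge3$.

Stratify the analytic set and restrict $\lambda$. We may assume that $\lambda$ lives on $\{0\}^2\times S$ in a coordinate polydisc $\mathbb D^n\Subset\Omega$, with $S$ compact and totally disconnected. For the last property, delete a countable dense family of real coordinate hyperplanes of measure zero and use inner regularity.

Lift $\lambda$ to a measure $\nu$ on $\Gamma$. By Step 1, $\nu=\mathrm{MA}(u)$ with $u\in\mathcal F(\mathbb D^n)$. The map
$$\pi:\mathbb D^n\to\Omega,\qquad\pi(z_1,y,x)=(z_1,z_1y,x),$$
is biholomorphic onto its image off $\{z_1=0\}$, and $\pi_*\nu=\lambda$.

Take continuous $u_j\in\mathcal E_0(\mathbb D^n)$ decreasing to $u$, and put
$$v_j=\sup\{v\in\mathrm{PSH}(\Omega):\ v\le0,\ v\circ\pi\le u_j\}.$$
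Then $v_j\in\mathcal E_0(\Omega)$, since $\pi(\mathbb D^n)\Subset\Omega$. Off the pluripolar set $\{z_1=0\}\cap\overline{\mathbb D^n}$, the obstacle is continuous: it equals $u_j\circ\pi^{-1}$ on the image of $\pi$, and $0$ elsewhere. By (F5),
$$\mathrm{MA}(v_j)\le\pi_*\mathrm{MA}(u_j).$$
Since $\mathbf m(u_j)\le\mathbf m(u)$, no mass escapes to the boundary, and the right side tends to $\lambda$. So $v_j$ decreases to some $v\in\mathcal F(\Omega)$ with $\mathrm{MA}(v)\le\lambda$. As $v\circ\pi\le u$, we have $v\ne0$. Hence $\mathrm{MA}(v)\neq0$.

**Step 4: conclusion.** By Steps 1 and 3 and (F4), every nonzero restriction of $\mu_1$ has a further nonzero restriction in $\mathcal M$. A maximal disjoint family of such restrictions gives
$$\mu_1=\sum_i\mathbf 1_{A_i}\mu_1,\qquad\mathbf 1_{A_i}\mu_1=\mathrm{MA}(w_i),$$
with countably many disjoint pluripolar Borel sets $A_i$. Lemma 10 and (F4) give $w\in\mathcal F$ with $\mathrm{MA}(w)\ge\mu_1$. By (F3), $\mu_0=\mathrm{MA}(w_0)$ with $w_0\in\mathcal F$. Then $\mathrm{MA}(w+w_0)\ge\mu$, and (F4) finishes the proof. ∎

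## 7. Proof of Theorem C

### Part (a)

Suppose the statement fails. Use (F3) on $H$, then (F1), (F4) and scaling. We obtain the following situation in a coordinate polydisc with $H=\{z_1=0\}$:

* $u\in\mathcal F(\mathbb D^n)$, and $\mu=\mathrm{MA}(u)$ is a probability measure with compact support in $H\cap r\mathbb D^n$ for some $r<1$;
* $\mu\le(dd^cv)^{n-1}$ on $H$ for some $v\in\mathcal E_0(\mathbb D^{n-1})$.

Put $u_t=\max(u,-t)$ and $\mu_t=\mathrm{MA}(u_t)$, so that $\mu_t\to\mu$. We have $\mu_t=\mu$ on $\{u>-t\}$ by [KH], and $\mu_t(H)=0$. Hence $\mu_t$ is carried by $\{u\le-t\}$.

**Step 1: $\mu_t$ lies very close to $H$.** Let $A$ be a compact subset of $\{u\le-t,\ |z_1|>e^{-s}\}$. Cover it by a finite union $A'$ of closed balls inside the open set $\{u<-t/2,\ |z_1|>e^{-s}\}$.

Let $w$ be $t/2$ times the relative extremal function of $A'$. It is continuous, lies in $\mathcal E_0$, and satisfies $w\ge u$. So $\mathrm{MA}(w)$ has mass at most $1$, and it is supported on $A'$. Integration by parts [Ce, Theorem 3.2] gives
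$$\int_H(-w)(dd^cw)^{n-1}\le\int(-\log|z_1|)\,\mathrm{MA}(w)\le s .$$
By (F2) and Cegrell's energy inequality on $H$,
$$\frac t2\,\mu_t(A)\le\int(-w)\,d\mu\le\int_H(-w)(dd^cv)^{n-1}\le C\Big(\int_H(-w)(dd^cw)^{n-1}\Big)^{1/n}\le Cs^{1/n}.$$
Take $s=(ct)^n$ with $c$ small and fixed. Then, for all large $t$,
$$\mu_t\big(r\mathbb D^n\cap\{|z_1|\le e^{-(ct)^n}\}\big)\ge\tfrac12.\tag{6}$$

**Step 2: this is impossible.** Write $z=(z_1,z')$ and put
$$\phi_t=t\max\Big(\frac{\log|z_1|}{(ct)^n},\ \frac{\log\|z'\|_\infty}{|\log r|},\ -1\Big)\in\mathcal E_0 .$$
The mass $\mathbf m(\phi_t)=c^{-n}|\log r|^{1-n}=:C_0$ does not depend on $t$. Since $n\ge2$, we have $\phi_t\to0$ pointwise off $H$.

Let $\lambda=dd^cu_1\wedge(dd^cu)^{n-1}$. By (F2), every $\phi\in\mathcal F$ satisfies
$$\int(-\phi)\,d\lambda=\int(-u_1)\,dd^c\phi\wedge(dd^cu)^{n-1}\le\mathbf m(\phi)^{1/n}.\tag{7}$$
On $H$ we have $\phi_t=t\phi_1<0$, so (7) forces $\lambda(H)=0$.

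For $t\ge1$ we have $u_t\ge u$ and $u_t\ge tu_1$. By (6) and (F2), for large $t$,
$$\frac t2\le\int(-\phi_t)\,d\mu_t\le t\int(-\phi_t)\,d\lambda .$$
Thus the bounded functions $-\phi_t$ tend to $0$ $\lambda$-almost everywhere, while their integrals are at least $1/2$. Using $\max(a,b)=a+b-\min(a,b)$ and dominated convergence, choose $t_1<t_2<\cdots$ inductively so that
$$\int\max_{i\le N}(-\phi_{t_i})\,d\lambda\ge N/4\qquad\text{for all }N .$$
By Lemma 10 and (7), the left side is at most $(C_0N)^{1/n}$. This is a contradiction for large $N$. ∎

### Part (b)

Suppose $\varphi\in DMA(X,\omega)$ has Monge–Ampère measure $\mu$. Choose coordinate balls $O\Subset B$ with $\mu(O)>0$. We construct a nonzero $u\in\mathcal F(B)$ with $\mathrm{MA}(u)\le\mu$. For $\mu$ as in (b), this contradicts (a).

Take smooth $\omega$-psh functions $\varphi_j\downarrow\varphi$. Let $\hat\varphi_j$ be the continuous $\omega$-psh function that equals $\varphi_j$ off $O$ and has zero Monge–Ampère measure in $O$. These functions decrease to some $\hat\varphi\ge\varphi$. If $\hat\varphi=\varphi$, the definition of $DMA$ would give $\mu(O)=0$. So $\hat\varphi\ne\varphi$.

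For $k\ge j$, let $u_{j,k}$ be the psh envelope on $B$ of $\min(0,\varphi_j-\hat\varphi_k)$. This obstacle is continuous and vanishes off $O$, so $u_{j,k}\in\mathcal E_0(B)$. We have $u_{j,k}+\hat\varphi_k\le\varphi_j$, with equality on the support of $\mathrm{MA}(u_{j,k})$. By (F5),
$$\mathrm{MA}(u_{j,k})\le\omega_{\varphi_j}^n .$$
The functions $u_{j,k}$ increase in $k$ and decrease in $j$. So $u_j=(\sup_ku_{j,k})^*$ satisfies the same bound, and decreases to some $u\in\mathcal F(B)$ with $\mathrm{MA}(u)\le\mu$. Finally, $u\le\varphi-\hat\varphi$ almost everywhere, so $u\ne0$. ∎
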